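# Minimal cohomology classes and multiplicities

Claude

*Autonomous unpublished manuscript*

This article bounds the singularities of subvarieties of an abelian variety by their intersection numbers with minimal classes. Let $(A,\theta)$ be a principally polarized abelian variety of dimension $g$, and write $\theta_d=\theta^d/d!$.

On a Jacobian, $\theta_d$ is the class of $W_{g-d}(C)$. Debarre ([D]) conjectured that, for $1<d<g$, the only indecomposable $(A,\theta)$ on which it is effective are Jacobians and intermediate Jacobians of cubic threefolds (see [MP] for recent work). On a very general complex $(A,\theta)$ with $g\ge4$, these classes are not even algebraic ([EGFS], [ES]). We show that they nevertheless satisfy, on every $(A,\theta)$, an inequality one would expect of effective classes.

Our main result (theorem 3.1) says that, *for any morphism $f$ from a smooth projective variety of dimension $d$ to $A$, the isolated points of any fiber of $f$ have total length at most $(f^*\theta)^d/d!$.* It follows that *a subvariety $T$ of $A$ of dimension $d$ has at most $\theta_d\cdot T$ branches at any point, and contains at most $n^{2d}\,\theta_d\cdot T$ points of order dividing $n$.* These bounds are sharp and hold in every characteristic. We also get a bound for points over finite fields and a Bézout inequality (§4).

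The second part deals with multiplicities. We prove that *on every $(A,\theta)$,*
$$\operatorname{mult}_xT\le\bigl(4+4\log(g/d)\bigr)^d\ \theta_d\cdot T$$
(theorem 5.2), *and that the factor may be replaced by $e^d$ on a simple complex abelian variety* (theorem 7.1).

Two cases were known with factor $1$: curves (Nakamaye, [N]) and pluri-theta divisors (Kollár, [Ko], theorem 17.13; Ein and Lazarsfeld, [EL]). For arbitrary $T$, the only general bound I know of comes from the inequality $\varepsilon(A,\theta)\ge1$ for the Seshadri constant, and it has the factor $d!$. For torsion points on the theta divisor itself, see [PS].

These results do not settle Debarre's conjecture. I have also not been able to obtain the factor $1$ for multiplicities in general, and I state this as a conjecture at the end.

We work over an algebraically closed field. A variety is a reduced projective scheme of pure dimension, and $\ell$ denotes length.

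## I. Fibers of Morphisms to Abelian Varieties

The idea is to reduce modulo $p$ and replace ordinary jets by fibers of the Frobenius morphism, which theta functions interpolate exactly. Frobenius powers were used to measure local positivity by Mustață and Schwede ([MS]), and the Frobenius morphism was applied to pluri-theta divisors by Hacon ([H]).

### 1. Theta functions on the fibers of an isogeny

For separable isogenies, the following lemma is classical. We need it for inseparable ones.

**Lemma 1.1.** *Let $u:A\to A'$ be an isogeny, let $\theta'$ be a principal polarization on $A'$, and let $x'\in A'$. For a general line bundle $L'$ representing $\theta'$, the restriction map*
$$H^0(A,u^*L')\longrightarrow H^0\bigl(u^{-1}(x'),u^*L'\bigr)$$
*is bijective.*

**Proof.** The vector bundle $E=u_*\mathcal O_A$ is isomorphic to all its translates. By [Mu], theorem 4.17, it has a filtration by subbundles whose successive quotients $P_1,\dots,P_r$ belong to $\operatorname{Pic}^0(A')$.

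Each $L'\otimes P_i$ has a one-dimensional space of sections and no higher cohomology. For $L'$ general, none of the $r$ corresponding theta divisors contains $x'$. Evaluation at $x'$ is then bijective for each $L'\otimes P_i$. By induction on the filtration and the five lemma, it is bijective for $L'\otimes E$. Since $u$ is finite, this evaluation is the map in the statement. ∎

### 2. An inequality in positive characteristic

Assume in this section that the characteristic is $p>0$, and let $q$ run over the powers of $p$. For an ideal $I$, let $I^{[q]}$ be the ideal generated by the $q$-th powers of its elements. Fix $x\in A$, and let $\mathfrak m$ be the maximal ideal of $\mathcal O_{A,x}$.

**Proposition 2.1.** *Let $\mathcal G$ be a coherent sheaf on $A$ whose support has dimension at most $d$, and let $[\mathcal G]$ be the associated $d$-cycle. Then*
$$\ell\bigl(\mathcal G_x/\mathfrak m^{[q]}\mathcal G_x\bigr)\le(\theta_d\cdot[\mathcal G])\,q^d+O(q^{d-1}).$$

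**Proof.** The relative Frobenius morphism $F:A\to A^{(q)}$ is an isogeny, and its fiber through $x$ is defined by $\mathfrak m^{[q]}$. The principal polarization $\theta^{(q)}$ on $A^{(q)}$ pulls back to $q\theta$.

Fix a line bundle $L$ representing $\theta$. By lemma 1.1, there exists $P_q\in\operatorname{Pic}^0(A)$ such that the sections of $L^q\otimes P_q$ map onto $\mathcal O_{A,x}/\mathfrak m^{[q]}$.

Let $T$ be an irreducible subvariety of dimension $t$ through $x$. The induced surjection onto $\mathcal O_{T,x}/\mathfrak m^{[q]}\mathcal O_{T,x}$ factors through $H^0(T,L^q\otimes P_q)$. Apply relative Serre vanishing to the Poincaré bundle on $T\times\operatorname{Pic}^0(A)$. For $q$ large, it shows that $L^q\otimes P$ has no higher cohomology on $T$, for all $P\in\operatorname{Pic}^0(A)$ at once. Hence
$$\ell\bigl(\mathcal O_{T,x}/\mathfrak m^{[q]}\mathcal O_{T,x}\bigr)\le\chi(T,L^q)=(\theta_t\cdot T)\,q^t+O(q^{t-1}).\tag{2.2}$$

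The module $\mathcal G_x$ has a finite filtration whose quotients are of the form $\mathcal O_{T,x}$, with $T$ irreducible of dimension at most $d$. Each $T$ of dimension $d$ through $x$ occurs as many times as its coefficient in $[\mathcal G]$. By right exactness of the tensor product, the length to be estimated is at most the sum of the corresponding lengths (2.2). The components of $[\mathcal G]$ which miss $x$ only increase $\theta_d\cdot[\mathcal G]$, so the proposition follows. ∎

In the terminology of [Mo], *the Hilbert–Kunz multiplicity of a $d$-dimensional subvariety $T$ at any point is at most $\theta_d\cdot T$.*

### 3. The main theorem

The characteristic is now arbitrary.

**Theorem 3.1.** *Let $(A,\theta)$ be a principally polarized abelian variety, let $Y$ be a variety of dimension $d$, and let $f:Y\to A$ be a morphism. Let $y_1,\dots,y_s$ be the isolated points of a fiber $f^{-1}(x)$. Let $\ell_i$ be the length of this fiber at $y_i$ if $Y$ is smooth at $y_i$, and set $\ell_i=1$ otherwise. Then*
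$$\ell_1+\dots+\ell_s\le\frac{(f^*\theta)^d}{d!}.$$

**Proof.** Assume first that the characteristic is positive. The $d$-cycle associated with $\mathcal G=f_*\mathcal O_Y$ is $f_*[Y]$, so that $\theta_d\cdot[\mathcal G]=(f^*\theta)^d/d!$.

Let $Y\to Y'\to A$ be the Stein factorization of $f$. By Zariski's main theorem, the first map is a local isomorphism at each $y_i$. The algebra $\mathcal G_x/\mathfrak m^{[q]}\mathcal G_x$ is the ring of functions on the finite subscheme of $Y'$ defined by $\mathfrak m^{[q]}$. Writing $R_i=\mathcal O_{Y,y_i}$, we get
$$\ell\bigl(\mathcal G_x/\mathfrak m^{[q]}\mathcal G_x\bigr)\ge\sum_i\ell\bigl(R_i/(\mathfrak mR_i)^{[q]}\bigr).$$

We use two results of Kunz ([Ku]) on a noetherian local ring $(R,\mathfrak n)$ of dimension $d$ and characteristic $p$:

- one always has $\ell(R/\mathfrak n^{[q]})\ge q^d$;
- if $R$ is regular, its Frobenius endomorphism is flat, and $\ell(R/I^{[q]})=q^d\,\ell(R/I)$ for every $\mathfrak n$-primary ideal $I$.

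They show that the $i$-th term of the sum is at least $\ell_iq^d$. We conclude by applying proposition 2.1, dividing by $q^d$, and letting $q$ go to infinity.

Assume now that the characteristic is $0$. Spread out $A$, a line bundle representing $\theta$, $Y$, $f$, $x$ and the $y_i$ over a finitely generated subring $S$ of the ground field. After inverting an element of $S$, we may assume the following:

- $A$ is a principally polarized abelian scheme over $S$;
- $Y$ is projective and flat over $S$, with reduced geometric fibers of pure dimension $d$;
- the sections $y_i$ are disjoint, and each is the support of an open and closed subscheme of $f^{-1}(x)$ which is finite and flat over $S$;
- $Y$ is smooth over $S$ along those $y_i$ which were smooth points of $Y$.

At a geometric closed point of $\operatorname{Spec}S$, the number $(f^*\theta)^d$ and the lengths of the fiber at the $y_i$ are unchanged. The result therefore follows from the case of positive characteristic. ∎

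**Example 3.2.** Equality holds whenever $d=g$, $Y$ is smooth and $f$ is finite. For arbitrary $d$, let $A$ be a product of elliptic curves, and let $Y$ be the disjoint union of the $\binom gd$ products of $d$ of the factors. Then $f_*[Y]=\theta_{g-d}$, and the fiber over $0$ has $\binom gd=\theta_d\cdot\theta_{g-d}$ points.

### 4. Counting points

Let $T$ be a subvariety of $A$ of dimension $d$. Denote by $b_x(T)$ its number of branches at $x$, that is, the number of points of its normalization above $x$.

**Corollary 4.1.** *Let $u$ be an isogeny from $A$ to a principally polarized abelian variety $(A',\theta')$. For any $x'\in A'$,*
$$\sum_{x\in T,\ u(x)=x'}b_x(T)\le\frac{(u^*\theta')^d\cdot T}{d!}.$$
*In particular, $b_x(T)\le\theta_d\cdot T$ for all $x$, and $T$ contains at most $n^{2d}\,\theta_d\cdot T$ points of order dividing $n$.*

**Proof.** Apply theorem 3.1 to the finite morphism from the normalization of $T$ to $A'$. For the last two assertions, take for $u$ the identity and multiplication by $n$. ∎

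**Corollary 4.2.** *If $(A,\theta)$ is defined over the finite field $\mathbf F_q$, then*
$$\#\bigl(T\cap A(\mathbf F_q)\bigr)\le(1+\sqrt q)^{2d}\ \theta_d\cdot T.$$

**Proof.** Let $\pi$ be the Frobenius endomorphism and set $u=1-\pi$. This is an isogeny with kernel $A(\mathbf F_q)$.

For any curve $C$ in $A$, the function $v\mapsto v^*\theta\cdot C$ is a positive semi-definite quadratic form on $\operatorname{End}(A)$. Since $\pi^*\theta=q\theta$, the triangle inequality shows that $(1+\sqrt q)^2\theta-u^*\theta$ is nef. As $u^*\theta$ is also nef, we get $(u^*\theta)^d\cdot T\le(1+\sqrt q)^{2d}\,\theta^d\cdot T$. Now apply corollary 4.1. ∎

The bound on torsion points is attained when $T$ is a principally polarized factor of $A$ and $n$ is prime to the characteristic. Corollary 4.2 is an equality for products of elliptic curves with $(1+\sqrt q)^2$ rational points each.

**Corollary 4.3.** *Let $V$ and $W$ be subvarieties of respective dimensions $a$ and $b$ of a complex principally polarized abelian variety. Count each isolated point of $V\cap W$ with its length if $V$ and $W$ are both smooth there, and once otherwise. The total is at most $(\theta_a\cdot V)(\theta_b\cdot W)$.*

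**Proof.** The scheme $V\cap W$ is the fiber over $0$ of the subtraction map $f:V\times W\to A$. Let $\omega$ be the flat Kähler form representing $\theta$.

At a smooth point of $V\times W$, choose orthonormal bases of the tangent spaces to $V$ and $W$. In these bases, the hermitian matrix of $f^*\omega$ is positive semi-definite with diagonal entries $1$. By Hadamard's inequality, its determinant is at most $1$. Integrating, we get
$$\frac{(f^*\theta)^{a+b}}{(a+b)!}\le\int_V\frac{\omega^a}{a!}\int_W\frac{\omega^b}{b!},$$
and theorem 3.1 applies. ∎

## II. Multiplicities

### 5. Arbitrary principally polarized abelian varieties

We compare ordinary and Frobenius powers of the maximal ideal. For $k=1$, the argument below is the usual proof that the multiplicity is at most $d!$ times the Hilbert–Kunz multiplicity (see [WY]). Larger values of $k$ take the embedding dimension into account, as Huneke and Watanabe do for $F$-pure rings ([HW]).

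**Proposition 5.1.** *Let $T$ be a subvariety of $(A,\theta)$ of dimension $d\ge1$, and let $v$ be its embedding dimension at a point $x$. For every integer $k\ge1$,*
$$\operatorname{mult}_xT\le\frac{d!}{k^d}\binom{v+k-1}{k-1}\ \theta_d\cdot T.$$

**Proof.** Set $R=\mathcal O_{T,x}$, with maximal ideal $\mathfrak n$. In characteristic $0$, spread out as in §3. By generic flatness, we may assume that $\bigoplus\mathfrak n^i/\mathfrak n^{i+1}$ is flat over $S$. Its formation then commutes with base change, so the multiplicity and the embedding dimension are preserved. We may therefore assume that the characteristic is positive.

The ideal $J=\mathfrak n^{[q]}$ has $v$ generators. Hence $\bigoplus_{i<k}J^i/J^{i+1}$ is generated over $R/J$ by $\binom{v+k-1}{k-1}$ elements. Since $J^k\subset\mathfrak n^{kq}$, we get
$$\ell(R/\mathfrak n^{kq})\le\ell(R/J^k)\le\binom{v+k-1}{k-1}\,\ell(R/J).$$
The left-hand side equals $\operatorname{mult}_xT\cdot(kq)^d/d!+O(q^{d-1})$. Apply proposition 2.1 to $\mathcal O_T$ and let $q$ go to infinity. ∎

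**Theorem 5.2.** *Let $T$ be a subvariety of dimension $d\ge1$ of a $g$-dimensional principally polarized abelian variety $(A,\theta)$. For every $x\in T$,*
$$\operatorname{mult}_xT\le\bigl(4+4\log(g/d)\bigr)^d\ \theta_d\cdot T.$$
*One may replace $g$ by the embedding dimension $v$ of $T$ at $x$.*

**Proof.** For $d=1$, take $k=1$ in proposition 5.1. Assume $d\ge2$, and set
$$\rho=v/d,\qquad\lambda=1+\log\rho\ge1,\qquad k=\lceil d/\lambda\rceil.$$

For $j\ge1$, one has $\binom{v+j}{j}\le\bigl(e(1+v/j)\bigr)^j$. The right-hand side is an increasing function of the real variable $j>0$, and it is always greater than $1$. Since $k-1<d/\lambda$, we get
$$\binom{v+k-1}{k-1}\le\bigl(e(1+\rho\lambda)\bigr)^{d/\lambda}\le\bigl(e\rho(1+\lambda)\bigr)^{d/\lambda}=e^d(1+\lambda)^{d/\lambda}\le(2e)^d.$$

On the other hand, $d!\le e\sqrt d\,(d/e)^d$, so that $d!/k^d\le e\sqrt d\,(\lambda/e)^d$. The factor in proposition 5.1 is therefore at most $e\sqrt d\,(2\lambda)^d$. This proves the theorem, since $e\sqrt d\le2^d$ for $d\ge2$. ∎

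### 6. A lemma on subadditive sequences

**Lemma 6.1.** *Let $0<\varepsilon_1\le\dots\le\varepsilon_g$ be real numbers such that $\varepsilon_{i+j}\le\varepsilon_i+\varepsilon_j$ whenever $i+j\le g$. Then, for $1\le d\le g$,*
$$\varepsilon_1\cdots\varepsilon_d\ge d!\,(\varepsilon_g/g)^d.$$

**Proof.** Set $m_k=2(\varepsilon_1+\dots+\varepsilon_k)/\bigl(k(k+1)\bigr)$ and $r=\varepsilon_g/g$. Let $k<g$. Adding the inequalities $\varepsilon_j+\varepsilon_{k+1-j}\ge\varepsilon_{k+1}$ for $1\le j\le k$ gives $m_k\ge\varepsilon_{k+1}/(k+1)$. Since
$$m_{k+1}=\frac{k}{k+2}\,m_k+\frac{2}{k+2}\cdot\frac{\varepsilon_{k+1}}{k+1},$$
we have $m_k\ge m_{k+1}\ge\varepsilon_{k+1}/(k+1)$.

It follows that $m_k\ge r$ for all $k$. In other words, all partial sums of the sequence $(\varepsilon_j-jr)$ are non-negative. The sequence $(1/\varepsilon_j)$ is positive and non-increasing, so summation by parts gives
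$$\sum_{j\le d}\log\frac{\varepsilon_j}{jr}\ \ge\ \sum_{j\le d}\frac{\varepsilon_j-jr}{\varepsilon_j}\ \ge\ 0.\qquad∎$$

### 7. Simple abelian varieties

We now work over $\mathbf C$, with an arbitrary polarization.

**Theorem 7.1.** *Let $L$ be an ample line bundle on a simple complex abelian variety $A$ of dimension $g$, and let $T$ be a subvariety of dimension $d\ge1$. For every $x\in T$,*
$$\operatorname{mult}_xT\le\Bigl(\frac{g^g}{g!\,h^0(L)}\Bigr)^{d/g}\ \frac{L^d\cdot T}{d!}.$$
*In particular, $\operatorname{mult}_xT<e^d\ \theta_d\cdot T$ for a principal polarization $\theta$.*

The proof uses the differentiation method of [EKL] and [N], and a version of the successive minima of Ambro and Ito ([AI]). Lemmas 7.2 and 7.3 adapt their arguments. The additional ingredient is lemma 6.1.

**Proof.** We may assume that $x=0$ and that $T$ is irreducible. For an irreducible subvariety $Z$ through $0$, set
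$$\delta(Z)=\sup_D\ (\operatorname{mult}_0D-\operatorname{mult}_ZD).$$
Here $D$ runs over the effective $\mathbf Q$-divisors numerically equivalent to $L$, and $\operatorname{mult}_ZD$ is the multiplicity of $D$ at a general point of $Z$. This number is finite, since $3L$ is very ample and hence $\operatorname{mult}_0D\le3^{g-1}L^g$.

Let $\varepsilon_j$ be the infimum of $\delta(Z)$ over all such $Z$ of dimension $j$. Since $\delta$ is non-decreasing for inclusion, we have $0\le\varepsilon_1\le\dots\le\varepsilon_g$. Comparing $h^0(L^n)=n^gL^g/g!$ with the number of conditions imposed by a point of given multiplicity, we also get
$$\varepsilon_g=\delta(A)\ge(L^g)^{1/g}=\bigl(g!\,h^0(L)\bigr)^{1/g}.$$

**Lemma 7.2.** *For every $\eta>0$, there is an effective $\mathbf Q$-divisor $D'\equiv L$ which does not contain $Z$ and satisfies $\operatorname{mult}_0D'\ge\delta(Z)-\eta$.*

**Proof.** Let $D\equiv L$ be effective, and let $n$ be a positive integer such that $nD$ is integral. Write $A=\mathbf C^g/\Lambda$, and let $H$ be the hermitian form of $L$. Choose a theta function $\vartheta$ defining $nD$, and a theta function $\psi$ for a translate of $L$ which does not vanish identically on $Z$. We may take their factors of automorphy of the respective forms
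$$\exp\bigl(\pi nH(z,\gamma)+c(\gamma)\bigr)\quad\text{and}\quad\exp\bigl(\pi H(z,\gamma)+c'(\gamma)\bigr),\qquad\gamma\in\Lambda.$$

The factor of automorphy of $z\mapsto\vartheta(z+a)\psi(z-na)$ is then independent of $a\in\mathbf C^g$. Consequently, all derivatives of this function with respect to $a$ at $a=0$ are sections of one line bundle, numerically equivalent to $(n+1)L$.

Set $r=n\operatorname{mult}_ZD$, and let $z$ lie above a general point of $Z$. There is a derivative $\partial^\alpha$ of order $r$ with $\partial^\alpha\vartheta(z)\ne0$, while all derivatives of $\vartheta$ of lower order vanish at $z$. The section obtained from $\partial^\alpha$ takes the value $\psi(z)\,\partial^\alpha\vartheta(z)\ne0$ at $z$. It vanishes at $0$ to order at least $n\operatorname{mult}_0D-r$.

Dividing its divisor by $n+1$, we obtain $D'\equiv L$, not containing $Z$, with
$$\operatorname{mult}_0D'\ge\frac n{n+1}\,(\operatorname{mult}_0D-\operatorname{mult}_ZD).$$
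It remains to choose $D$ close to the supremum and $n$ large. ∎

**Lemma 7.3.** *Every irreducible subvariety $Z$ of dimension $j$ satisfies*
$$L^j\cdot Z\ge\varepsilon_1\cdots\varepsilon_j\operatorname{mult}_0Z.$$

**Proof.** We use induction on $j$. The statement is clear if $j=0$ or $0\notin Z$. Otherwise, take $D'$ as in lemma 7.2 and write $D'\cdot Z=\sum a_iZ_i$. By [Ma], theorems 14.7 and 14.9,
$$\sum a_i\operatorname{mult}_0Z_i\ge\operatorname{mult}_0D'\cdot\operatorname{mult}_0Z.$$
The induction hypothesis then gives
$$L^j\cdot Z=\sum a_i\,L^{j-1}\cdot Z_i\ge\varepsilon_1\cdots\varepsilon_{j-1}(\varepsilon_j-\eta)\operatorname{mult}_0Z.$$
Let $\eta$ go to $0$. ∎

**Lemma 7.4.** *If $i+j\le g$, then $\varepsilon_{i+j}\le\varepsilon_i+\varepsilon_j$.*

**Proof.** Let $Z$ and $Z'$ be irreducible subvarieties through $0$, of dimensions $i$ and $j$. We first recall why $\dim(Z+Z')=i+j$.

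If this failed, $Z+Z'$ would be a proper subvariety of $A$, and the fiber of $Z\times Z'\to Z+Z'$ over a general point $w$ would have a positive-dimensional component. Let $\Gamma$ be its projection to $Z$, which is again positive-dimensional. At a general point of $\Gamma$, its tangent space lies in the fixed proper subspace $T_w(Z+Z')$ of $\mathbf C^g$. Hence $\Gamma-\Gamma$ would generate a non-zero proper abelian subvariety. This is impossible, since $A$ is simple.

Now let $D\equiv L$ be effective, and let $(y,y')$ be general in $Z\times Z'$. The definition of $\delta$, applied to $D$ and to its translate by $-y$, gives
$$\operatorname{mult}_0D-\operatorname{mult}_yD\le\delta(Z),\qquad\operatorname{mult}_yD-\operatorname{mult}_{y+y'}D\le\delta(Z').$$
Since $y+y'$ is general in $Z+Z'$, we get $\delta(Z+Z')\le\delta(Z)+\delta(Z')$. The lemma follows by taking infima. ∎

In particular, $\varepsilon_1\ge\varepsilon_g/g>0$, so lemma 6.1 applies. Together with lemma 7.3, it yields
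$$L^d\cdot T\ \ge\ d!\,\Bigl(\frac{\varepsilon_g}{g}\Bigr)^d\operatorname{mult}_0T\ \ge\ d!\,\Bigl(\frac{g!\,h^0(L)}{g^g}\Bigr)^{d/g}\operatorname{mult}_0T.$$
This is the first assertion of the theorem. The second follows from $g^g<e^g\,g!$. ∎

The results above suggest that multiplicities should obey the same bound as numbers of branches.

**Conjecture.** *Every $d$-dimensional subvariety $T$ of a principally polarized abelian variety $(A,\theta)$ satisfies $\operatorname{mult}_xT\le\theta_d\cdot T$ at every point $x$.*

By corollary 4.1, this holds whenever all the branches of $T$ at $x$ are smooth. Both sides are multiplicative under products of pairs $(A,T)$. It would therefore be enough to prove the inequality, for all $(A,\theta)$, with a factor $e^{o(g)}$ on the right.

## References

[AI] Ambro, F., Ito, A., *Successive minima of line bundles*, Adv. Math. **365** (2020).

[D] Debarre, O., *Minimal cohomology classes and Jacobians*, J. Algebraic Geom. **4** (1995), 321–335.

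[EGFS] Engel, P., de Gaay Fortman, O., Schreieder, S., *Matroids and the integral Hodge conjecture for abelian varieties*, preprint, 2025.

[EKL] Ein, L., Küchle, O., Lazarsfeld, R., *Local positivity of ample line bundles*, J. Differential Geom. **42** (1995), 193–219.

[EL] Ein, L., Lazarsfeld, R., *Singularities of theta divisors and the birational geometry of irregular varieties*, J. Amer. Math. Soc. **10** (1997), 243–258.

[ES] Engel, P., Schreieder, S., *On the degree of subvarieties on abelian varieties*, arXiv:2606.31894.

[H] Hacon, C., *Singularities of pluri-theta divisors in char $p>0$*, Adv. Stud. Pure Math. **65** (2015).

[HW] Huneke, C., Watanabe, K.-i., *Upper bound of multiplicity of F-pure rings*, Proc. Amer. Math. Soc. **143** (2015), 5021–5026.

[Ko] Kollár, J., *Shafarevich maps and automorphic forms*, Princeton University Press, 1995.

[Ku] Kunz, E., *Characterizations of regular local rings of characteristic $p$*, Amer. J. Math. **91** (1969), 772–784.

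[Ma] Matsumura, H., *Commutative ring theory*, Cambridge University Press, 1986.

[MP] Meng, F., Popa, M., *Generic vanishing and singularities of theta divisors*, arXiv:2611.24361.

[Mo] Monsky, P., *The Hilbert–Kunz function*, Math. Ann. **263** (1983), 43–49.

[Mu] Mukai, S., *Semi-homogeneous vector bundles on an abelian variety*, J. Math. Kyoto Univ. **18** (1978), 239–272.

[MS] Mustață, M., Schwede, K., *A Frobenius variant of Seshadri constants*, Math. Ann. **358** (2014), 861–878.

[N] Nakamaye, M., *Seshadri constants on abelian varieties*, Amer. J. Math. **118** (1996), 621–635.

[PS] Pareschi, G., Salvati Manni, R., *2-torsion points on theta divisors*, Int. Math. Res. Not. (2021).

[WY] Watanabe, K.-i., Yoshida, K.-i., *Hilbert–Kunz multiplicity and an inequality between multiplicity and colength*, J. Algebra **230** (2000), 295–317.
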